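\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}[1]{\mathbf{1}_{#1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[The Alber equation]{Large data scattering for the Alber equation in Schatten classes}
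\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Alber equation
\begin{equation*}
 i\partial_t\gamma=[-\partial_x\partial_y+\rho_\gamma,\gamma]
\end{equation*}
on $\R^2$, which governs the covariance of a random train of gravity waves on deep water. The equation is scaling critical and its energy has no sign. We prove that every selfadjoint datum in a Schatten class $\Sch^p$ with $p<3/2$, of any size, generates a unique global solution, and that this solution scatters. The mass may be infinite. The range of $p$ is optimal, in the sense that for $p=3/2$ the density of a free solution can be identically infinite. The proof combines an estimate on half spaces bounded by null lines with a unique continuation argument based on complex dilations.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The \emph{Alber equation} is the evolution equation
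\begin{equation}\label{eq:alber}
 i\partial_t\gamma=[-\square+\rho_\gamma,\gamma],\qquad \gamma(0)=\gamma_0,\qquad \square=\partial_x\partial_y,
\end{equation}
for a selfadjoint operator $\gamma(t)$ on $L^2(\R^2)$. The \emph{density} of $\gamma=\sum\lambda_m|f_m\rangle\langle f_m|$ is the function $\rho_\gamma=\sum\lambda_m|f_m|^2$, acting by multiplication. Alber \cite{Alber} derived \eqref{eq:alber}, written for the Wigner transform of $\gamma$, as the equation for the covariance of a narrow banded Gaussian sea. The dispersion of gravity waves on deep water is indefinite, and $x,y$ are its null coordinates. We do not require $\gamma\ge0$, so both signs of the coupling are included.

The flow conjugates $\gamma_0$ by unitary operators. Thus all the Schatten norms $\|\gamma\|_{\Sch^p}=(\sum|\lambda_m|^p)^{1/p}$ are conserved. They are also scale invariant, so the problem is critical in each $\Sch^p$. The energy is indefinite and gives no control of the solution.

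The Cauchy problem was first studied in \cite{AAPS}, where one finds local existence for smooth perturbations of a homogeneous sea and a linear stability theory. For the elliptic analogue of \eqref{eq:alber}, data of infinite trace are handled by the Strichartz estimates for orthonormal systems \cite{FLLS}, \cite{FS1}. These give global solutions of any size when the interaction is a convolution which makes the problem subcritical \cite{FS1}. For \eqref{eq:alber} the same method gives local solutions, and global ones for small data. We know of no scattering result for large data.

Two special cases show what can be expected.

\begin{example}\label{exa:free}
Consider the free evolution $e^{it\square}\gamma_0e^{-it\square}$. A wave of frequency $(\xi,\eta)$ travels with velocity $v=(\eta,\xi)$. Let $g_{z,v}$ be a normalized Gaussian with center $z\in\R^2$ and velocity $v$, and for $f\ge0$ put
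\begin{equation*}
 \gamma_0=\iint f(z,v)\,|g_{z,v}\rangle\langle g_{z,v}|\,dz\,dv .
\end{equation*}
By interpolation $\|\gamma_0\|_{\Sch^p}\lesssim\|f\|_{L^p}$, and the density at time $t$ is the convolution of a Gaussian with $\int f(z-tv,v)dv$. For instance, $f=(1+|z|)^{-a}(1+|v|)^{-a}$ with $4/3<a\le2$ gives a datum of infinite mass which lies in $\Sch^p$ for some $p<3/2$.

On the other hand, let $f=(|v|^2\log|v|)^{-1}$ on the set where $|v|\ge2$ and $\min_{|t|\le1}|z+tv|\le1$, and let $f=0$ elsewhere. The sections of this set at fixed $v$ have area $\lesssim|v|$, hence $\gamma_0\in\Sch^{3/2}$. But $\int f(z-tv,v)dv=\infty$ for $|z|,|t|\le1$, so the density is infinite everywhere for $|t|\le1$. Thus for $p\ge3/2$ the nonlinear term is not defined even on free solutions. Coherent states are used in a similar way in \cite{FLLS} to disprove the endpoint estimate.
\end{example}

\begin{example}\label{exa:pure}
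For $\gamma=|u\rangle\langle u|$, equation \eqref{eq:alber} reduces to the hyperbolic Schr\"odinger equation
\begin{equation}\label{eq:hnls}
 iu_t+\square u=|u|^2u .
\end{equation}
Ghidaglia and Saut developed the local and small data theory \cite{GS1} and proved that there are no localized travelling waves \cite{GS2}. Rogers and Vargas \cite{RV} showed that a solution which blows up must concentrate mass. Dodson, Marzuola, Pausader and Spirn \cite{DMPS} proved a profile decomposition, and recorded the conjecture that all $L^2$ solutions are global and scatter. An approach to global existence for regular data was proposed in \cite{Totz}; we do not use it. Large data scattering is known for the defocusing elliptic equation \cite{Dodson}, where the sign of the energy is essential, and for the integrable defocusing Davey--Stewartson II equation \cite{NRT}.
\end{example}

\begin{remark}\label{rem:boost}
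Besides the lack of a positive energy, there are two difficulties. First, the variables $x$ and $y$ can be rescaled independently. A solution might therefore fail to disperse by contracting in $y$ while it spreads in $x$. Second, when $p>1$ the density need not be integrable, and the usual virial and Morawetz functionals are not available.
\end{remark}

We fix once and for all $1\le p<3/2$, and exponents $q,r,s$ such that
\begin{equation}\label{eq:exps}
 4<r<6,\qquad \frac1q+\frac1r=\frac12,\qquad s=\frac{4r}{r+2}>2p .
\end{equation}
This is possible by taking $r$ close to $6$. Notice that $2<s<3<q<4$. If $V\in L^{q/2}_{t,loc}L^{r/2}_{x,y}$ is real valued, the equation $iu_t+\square u=Vu$ has a unitary propagator $U_V(t)$, by the Strichartz estimates.

\begin{definition}\label{def:sol}
A \emph{solution} of \eqref{eq:alber} is a family $\gamma(t)=U_V(t)\gamma_0U_V(t)^*$, where $V\in L^{q/2}_{t,loc}L^{r/2}_{x,y}$ is real valued and $V(t)=\rho_{\gamma(t)}$ for a.e.\ $t$.
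\end{definition}

Our results are the following.

\subsection*{Global existence and scattering}
For every selfadjoint $\gamma_0\in\Sch^p$, equation \eqref{eq:alber} has a unique global solution. It satisfies
\begin{equation*}
 \|\rho_\gamma\|_{L^{q/2}(\R;L^{r/2}(\R^2))}\le C(\|\gamma_0\|_{\Sch^p}),
\end{equation*}
and $e^{-it\square}\gamma(t)e^{it\square}$ converges in $\Sch^p$ as $t\to\pm\infty$ (see Theorem \ref{the:main}). No assumption is made on the size, sign, rank or regularity of the datum, and by Example \ref{exa:free} the theorem covers all the Schatten classes on which the free density is always finite. The case of rank one is the conjecture recalled in Example \ref{exa:pure}.

\subsection*{A half space estimate}
After a Fourier transform in $x$ only, the free equation becomes a transport equation in $y$. We deduce that if a solution is small in a half plane $y>Y(t)$, with $Y$ affine, at two times, then it is small there in between, in a spacetime norm. The constant does not depend on the length of the time interval, nor on the size of the solution elsewhere (see Theorem \ref{the:half}). This estimate takes the place of the Morawetz inequality, and it holds in Schatten norms.

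\subsection*{Absence of minimal solutions}
We follow the concentration compactness scheme of \cite{KM}, \cite{TVZ}. If scattering fails, there is a solution whose orbit is compact modulo symmetries. By the half space estimate, we can choose it so that it contracts geometrically in $y$ and spreads geometrically in $x$ (Theorem \ref{the:contr}). Such a solution decays exponentially in $y$, and its tail is analytic in a complex sector of fixed angle (Theorems \ref{the:exp} and \ref{the:sector}). A complex dilation of $(t,y)$ then carries the smallness of the tail backwards in time, and this is incompatible with the contraction.

\bigskip

The argument gives no explicit form of the function $C$. We also leave open the case of large perturbations of a homogeneous sea, where $\gamma_0$ is not a compact operator.

\section{A half space estimate}\label{sec:half}

It is convenient to write \eqref{eq:alber} as a system. Let $E=\ell^2(\Z\setminus\{0\})$, with norm $|\cdot|$. We identify a sequence $\phi=(\phi_m)$ of functions in $L^2(\R^2)$ with the operator $E\to L^2$ which maps the $m$-th basis vector to $\phi_m$. We denote by $\tn\phi$ its $\Sch^s$ norm, and by $\cX$ the corresponding Banach space. In terms of the Gram matrix of the $\phi_m$,
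\begin{equation}\label{eq:norm}
 \tn\phi^s=\Tr\bigl(\Gram(\phi)^{s/2}\bigr),\qquad
 \sup_m\|\phi_m\|_{L^2}\le\tn\phi\le\|\phi\|_{L^2(\R^2;E)} .
\end{equation}
Finite sequences are dense in $\cX$, and complex conjugation is an isometry. A bounded operator $T$ on $L^2$ acts on each component, with $\tn{T\phi}\le\|T\|\,\tn\phi$.

For $E$ valued functions of $(t,x,y)$ we use the spaces
\begin{equation*}
 S=L^q_tL^r_{x,y},\qquad N=L^{q/3}_tL^{r/3}_{x,y},
\end{equation*}
and we write $S(D)$, $N(D)$ for the restrictions to a region or a time interval $D$. A pair $(a,b)$ is \emph{admissible} if $1/a+1/b=1/2$ and $2\le b<\infty$. The exponents of $S$ are admissible, and those of $N$ are dual to an admissible pair.

The estimate of Frank and Sabin for orthonormal systems reads
\begin{equation}\label{eq:FS}
 \|e^{it\square}\phi\|_S\lesssim\tn\phi .
\end{equation}
We recall their proof \cite{FS2}, which uses only that $e^{it\square}$ is unitary with a kernel bounded by $C/|t|$. Let $T_z$ be the operator on $L^2(\R^3)$ with kernel $\Gamma(\frac{z+1}2)^{-1}|t-\tau|^ze^{i(t-\tau)\square}$. For $\Re z=-1$ it is bounded, being conjugate to a bounded Fourier multiplier in $t$. For $\Re z=\beta:=q/2-1\in(1/2,1)$, the Hardy--Littlewood--Sobolev inequality bounds the $\Sch^2$ norm of $W_1T_zW_2$ by the product of the $L^{2/\beta}_tL^2_{x,y}$ norms of $W_1,W_2$. By complex interpolation, $\|WT_0\overline W\|_{\Sch^q}\lesssim\|W\|^2_{L^r_tL^q_{x,y}}$. Since $q=(s/2)'$, this is the dual form of \eqref{eq:FS}.

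A hat will denote the Fourier transform in the variable $x$ only. The equation $iu_t+\square u=F$ becomes $\widehat u_t+\xi\widehat u_y=-i\widehat F$, so that for any two times $t,t'$
\begin{equation}\label{eq:char}
 \widehat u(t,y,\xi)=\widehat u(t',y-(t-t')\xi,\xi)-i\int_{t'}^t\widehat F(\tau,y-(t-\tau)\xi,\xi)\,d\tau .
\end{equation}
We label the characteristic lines $y=c+t\xi$ by $(c,\xi)\in\R^2$. For a function $G(c,\xi)\ge0$ we put $G^t(y,\xi)=G(y-t\xi,\xi)$, and we say that $h$ is \emph{dominated} by $G$ if $|\widehat h(t)|\le G^t$. Bounds of this type were used by Tartar \cite{Tartar} for semilinear hyperbolic systems. We also set
\begin{equation*}
 \cR F(c,\xi)=\int|\widehat F(t,c+t\xi,\xi)|\,dt .
\end{equation*}

\begin{lemma}\label{lem:rays}
\textup{(i)} If $h$ is dominated by $G$ and $(a,b)$ is admissible, then $\|h\|_{L^aL^b}\lesssim\|G\|_{L^2}$.

\textup{(ii)} We have $\|\cR F\|_{L^2}\lesssim\|F\|_N$.

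\textup{(iii)} Let $\ell\ne0$ be a linear form in $(c,\xi)$, let $K>0$ and $0<\delta\le1/2$. Assume $|F|\le|h_1||h_2||h_3|$, where $h_1$ is dominated by a function $G$ supported in $|\ell|\le\delta K$. Then
\begin{equation*}
 \|\cR F\|_{L^2(|\ell|\ge K)}\lesssim\delta^{1/3}\|G\|_{L^2}\|h_2\|_S\|h_3\|_S .
\end{equation*}
\end{lemma}

\begin{proof}
The Strichartz estimate for the transport equation \cite{CP}, \cite{KT} states that
\begin{equation*}
 \|G^t\|_{L^a_tL^b_yL^{b'}_\xi}\lesssim\|G\|_{L^2}
\end{equation*}
for admissible $(a,b)$. This gives (i) by the Hausdorff--Young inequality. Given $H\ge0$ with $\|H\|_{L^2}=1$, define $\psi$ by $\widehat\psi=H^t\widehat F/|\widehat F|$. Then $\psi$ is dominated by $H$ and
\begin{equation}\label{eq:dual}
 \iint H\,\cR F\,dc\,d\xi=\iiint\langle F,\psi\rangle_E\,dt\,dx\,dy ,
\end{equation}
so (ii) follows from (i).

To prove (iii), take $H$ supported in $|\ell|\ge K$. For fixed $(t,y)$ the function $\xi\mapsto\ell(y-t\xi,\xi)$ is affine, and its slope $d$ vanishes for at most one $t$. Hence $G^t(y,\cdot)$ is supported in an interval of length $2\delta K/|d|$, at distance at least $K/(2|d|)$ from the support of $H^t(y,\cdot)$. By Cauchy--Schwarz,
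\begin{equation*}
 \|\psi\|_{L^2_x}^2\|h_1\|_{L^\infty_x}^2\lesssim\delta\iint|\xi-\xi'|\,H^t(y,\xi)^2G^t(y,\xi')^2\,d\xi\,d\xi' .
\end{equation*}
The map $(t,y)\mapsto(y-t\xi,y-t\xi')$ has Jacobian $|\xi-\xi'|$. Thus $|\psi||h_1|$ has norm $\lesssim\delta^{1/2}\|G\|_{L^2}$ in $L^2(\R^3)$. Its norm in $L^\infty L^1$ is at most $\|G\|_{L^2}$, so its norm in $L^{r/2}L^{q/2}$ is $\lesssim\delta^{2/r}\|G\|_{L^2}$. We conclude by H\"older's inequality in \eqref{eq:dual}.
\end{proof}

We now consider the system
\begin{equation}\label{eq:sys}
 iu_t+\square u=F(u),\qquad F(u)=\Bigl(\sum_m\sgn(m)|u_m|^2\Bigr)u,\qquad u(0)=\phi\in\cX .
\end{equation}
We have $\|F(u)-F(v)\|_N\lesssim(\|u\|_S+\|v\|_S)^2\|u-v\|_S$, and by Lemma \ref{lem:rays} the Duhamel operator maps $N$ to $S\cap C_tL^2$. Together with \eqref{eq:FS}, the usual contraction argument gives the following facts.

There is a unique maximal solution $u\in C((T_-,T_+);\cX)\cap S_{loc}$. It depends continuously on $\phi$ on compact intervals. If its $S$ norm is finite on $[0,T_+)$, then $T_+=\infty$ and $e^{-it\square}u(t)$ converges in $\cX$; every element of $\cX$ is such a limit. If $\|e^{it\square}\phi\|_{S(I)}$ is small on an interval $I\ni0$, then $u$ exists on $I$ and has at most twice this norm. Since the potential is real, $\Gram(u(t))$ is constant. Finally, splitting $I$ into intervals of small $S$ norm we obtain the \emph{stability} property: if $v$ solves \eqref{eq:sys} on $I$ with an additional source $e$, if $\|v\|_{S(I)}\le A$, and if
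\begin{equation*}
 \|e\|_{N(I)}+\|e^{it\square}(\phi-v(0))\|_{S(I)}
\end{equation*}
is small enough in terms of $A$, then $u$ exists on $I$ and $\|u-v\|_{S(I)}\le1$.

In the next proof we integrate forwards or backwards in time according to the sign of the velocity, as in the weighted estimates of Kenig, Ponce and Vega \cite{KPV}. In a null direction this splitting is exact and no weight is needed.

\begin{theorem}\label{the:half}
There exist $\epsilon_0>0$ and $C_0\ge1$ with the following property. Let $u$ solve \eqref{eq:sys} on a compact interval $[t',t'']$, let $Y(t)$ be an affine function, and let $D=\{t'\le t\le t'',\ y>Y(t)\}$. If
\begin{equation*}
 \delta:=\tn{\one{y>Y(t')}u(t')}+\tn{\one{y>Y(t'')}u(t'')}\le\epsilon_0 ,
\end{equation*}
then
\begin{equation}\label{eq:half}
 \|u\|_{S(D)}+\sup_{t'\le t\le t''}\tn{\one{y>Y(t)}u(t)}\le C_0\delta .
\end{equation}
The same holds for the region $y<Y(t)$, and with $x$ in place of $y$.
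\end{theorem}

\begin{proof}
By a translation and a Galilean transformation $u\mapsto e^{ix\xi_0}u(t,x,y-\xi_0t)$ we may assume $Y=0$. Let $R\ge0$ and $D_R=D\cap\{y>R\}$. On $D_R$ we apply \eqref{eq:char} starting from $t'$ when $\xi<0$, and from $t''$ when $\xi>0$. In both cases the segment of integration stays in $y>R$. Denoting by $\Pi_\pm$ the projections on $\pm\xi>0$, we obtain on $D_R$
\begin{equation}\label{eq:split}
 u=\Pi_-e^{i(t-t')\square}\one{y>R}u(t')+\Pi_+e^{i(t-t'')\square}\one{y>R}u(t'')+h,
\end{equation}
where $h$ is dominated by $\cR(\one{D_R}F(u))$. By \eqref{eq:norm}, \eqref{eq:FS} and Lemma \ref{lem:rays},
\begin{equation*}
 \|u\|_{S(D_R)}+\sup_t\tn{\one{y>R}u(t)}\le C\delta+C\|u\|^3_{S(D_R)} .
\end{equation*}
The norm $\|u\|_{S(D_R)}$ is continuous in $R$ and tends to $0$ as $R\to\infty$. If $\epsilon_0$ is small, a continuity argument gives $\|u\|_{S(D_R)}\le2C\delta$ for all $R\ge0$, and \eqref{eq:half} follows. The other cases are identical.
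\end{proof}

\section{Minimal solutions}\label{sec:minimal}

Fix $B>0$, put $\mu_m=B|m|^{-1/p}$, and consider the class
\begin{equation*}
 \cB=\{\phi\colon\Gram(\phi)\le\operatorname{diag}(\mu_m)\},\qquad M(\phi)=\sum_m2^{-|m|}\|\phi_m\|_{L^2}^2 .
\end{equation*}
Both $\cB$ and $M$ are preserved by the flow. Since $s>2p$, the tails are uniformly small:
\begin{equation}\label{eq:tail}
 \tn{(\phi_m)_{|m|>L}}\le\tau_L:=\Bigl(\sum_{|m|>L}\mu_m^{s/2}\Bigr)^{1/s}\to0\quad(L\to\infty),\qquad\phi\in\cB .
\end{equation}
Hence on $\cB$ convergence in $\cX$ is the same as convergence in the Hilbert norm $M^{1/2}$. Our goal is to prove that
\begin{equation}\label{eq:goal}
 \sup\{\|u\|_S\colon u\text{ is a maximal solution of \eqref{eq:sys} with values in }\cB\}<\infty .
\end{equation}
From now on we assume that \eqref{eq:goal} is false; a contradiction will be reached in Section \ref{sec:scatt}. Let $M_c<\infty$ be the supremum of the numbers $M'$ such that \eqref{eq:goal} holds for the solutions with $M\le M'$. By the small data theory, $M_c>0$. Let $\cA$ be the set of all $\phi\in\cB$ with $M(\phi)=M_c$ whose maximal solution has infinite $S$ norm both for $t>0$ and for $t<0$. We call these solutions \emph{minimal}.

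Let $\cG_0$ be the group of the transformations
\begin{equation}\label{eq:group}
 \phi\mapsto(\alpha\sigma)^{-1/2}e^{i(\theta+x\xi_0+y\eta_0)}\phi\Bigl(\frac{x-x_0}\alpha,\frac{y-y_0}\sigma\Bigr),\qquad\alpha,\sigma>0,
\end{equation}
and let $\cG$ be the group of the products $g_0e^{it_0\square}$ with $g_0\in\cG_0$. Each $g\in\cG$ acts on free solutions by a unimodular factor and an affine change of the variables $(t,x,y)$, normalized in $L^4(\R^3)$. Under \eqref{eq:group} time is dilated by $\alpha\sigma$. This action on spacetime functions preserves the admissible norms and equation \eqref{eq:sys}.

We write $g_n\to\infty$ if the parameters of $g_n$ leave every compact set, the phase being ignored. In that case the affine maps leave every compact subset of the affine group, and
\begin{equation}\label{eq:decouple}
 \bigl\||v|\,|g_nw|\bigr\|_{L^{q/2}L^{r/2}}\to0\qquad\text{for }v,w\in S .
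\end{equation}
Indeed, by density and interpolation it is enough to show convergence in $L^2(\R^3)$ when $v,w$ are the characteristic function of a ball. The square of that norm is $\lesssim\prod\min(d_i,d_i^{-1})^{1/2}$, where $d_i$ are the singular values of the linear part. If these stay bounded, it vanishes when the translation is large. Applying \eqref{eq:decouple} to free solutions, we also see that $g_n\to0$ weakly as operators on $L^2(\R^2)$.

We need the refined Strichartz estimate of \cite[Section 4.1]{DMPS}, which goes back to \cite{RV}. It states that, for a fixed Schwartz function $\chi$ and all scalar $f\in L^2(\R^2)$,
\begin{equation}\label{eq:refined}
 \|e^{it\square}f\|_{L^4(\R^3)}\lesssim\sup_{g\in\cG}|\langle f,g\chi\rangle|^{1/21}\,\|f\|_{L^2}^{20/21}.
\end{equation}
By interpolation the same holds for the $S$ norm, with a different positive exponent in place of $1/21$.

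\begin{lemma}\label{lem:PS}
The set $\cA$ is nonempty and closed. Every sequence in $\cA$ has a subsequence which converges in $\cX$ modulo $\cG_0$.
\end{lemma}

\begin{proof}
Let $u^n$ be solutions in $\cB$ with $\limsup M(u^n)\le M_c$, whose $S$ norms for $t>0$ and for $t<0$ both tend to infinity or are infinite. Such sequences exist by the definition of $M_c$. We show that a subsequence of $\phi^n=u^n(0)$ converges modulo $\cG_0$ to an element with $M=M_c$. By stability the limit is in $\cA$, and $\cA$ is closed, so this proves the Lemma.

Extracting successive weak limits modulo $\cG$ in the Hilbert norm $M^{1/2}$, we obtain in the usual way, along a subsequence,
\begin{equation*}
 \phi^n=\sum_{j\le J}g^j_n\psi^j+w^{n,J},\qquad(g_n^j)^{-1}g_n^k\to\infty\quad(j\ne k).
\end{equation*}
Here $\lim_J\limsup_n\sup_g|\langle w_m^{n,J},g\chi\rangle|=0$ for each $m$, and entry by entry
\begin{equation}\label{eq:gram}
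 \Gram(\phi^n)=\sum_{j\le J}\Gram(\psi^j)+\Gram(w^{n,J})+o(1).
\end{equation}
In particular $\psi^j\in\cB$ and $\sum M(\psi^j)\le M_c$. The function $P\mapsto\Tr P^{s/2}$ is monotone and superadditive on positive operators, so $\sum\tn{\psi^j}^s<\infty$. Moreover
\begin{equation}\label{eq:rem}
 \lim_J\limsup_n\|e^{it\square}w^{n,J}\|_S=0 .
\end{equation}
To see this, split the components of $w^{n,J}$ into three groups. Those with $|m|\le L$ are handled by \eqref{eq:refined}. Those with $L<|m|\le L'$ contribute $\lesssim\tau_L+o(1)$, by \eqref{eq:FS} and \eqref{eq:gram}. Those with $|m|>L'$ contribute $\lesssim(J+1)\tau_{L'}$. We let $n,L',J,L$ tend to infinity in this order.

Write $g_n^j=h_n^je^{it_n^j\square}$ with $h_n^j\in\cG_0$. We may assume that $t_n^j=0$ or $t_n^j\to\pm\infty$. Let $v^j$ be the maximal solution such that $v^j(t_n^j)-e^{it_n^j\square}\psi^j\to0$; it has the same Gram matrix as $\psi^j$.

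Suppose that $M(\psi^j)<M_c$ for all $j$. Then every $v^j$ is global and belongs to $S$. Since $q>s$, the small data theory gives $\sum\|v^j\|_S^q<\infty$. By \eqref{eq:decouple} and the triangle inequality in $L^1L^{r/q}$, the sum $v^{n,J}=\sum_{j\le J}g_n^jv^j$ satisfies
\begin{equation*}
 \limsup_n\|v^{n,J}\|_S^q\le\sum_j\|v^j\|_S^q,\qquad
 \Bigl\|F(v^{n,J})-\sum_{j\le J}F(g_n^jv^j)\Bigr\|_N\to0 .
\end{equation*}
By \eqref{eq:rem} and stability, $\|u^n\|_S$ is bounded for large $n$, which is a contradiction.

Hence there is only one profile, $M(\psi^1)=M_c$, and $w^{n,1}\to0$ in $\cX$. If $t_n^1\to\pm\infty$, the free evolution of $\phi^n$ is small in $S(\pm t>0)$, which is again impossible. Thus $t_n^1=0$.
\end{proof}

We now attach positions and widths to the elements of $\cA$. By \eqref{eq:norm}, $\nu=\inf_\cA\tn\phi$ is positive. Fix $\epsilon>0$ with $2\epsilon\le\epsilon_0$ and $8C_0\epsilon\le\nu$. For $\phi\in\cA$ put
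\begin{equation*}
 y^+=\min\{Y\colon\tn{\one{y>Y}\phi}\le\epsilon\},\qquad
 y^-=\max\{Y\colon\tn{\one{y<Y}\phi}\le\epsilon\} .
\end{equation*}
Define $x^\pm$ in the same way, and $\xi^\pm,\eta^\pm$ by cutting in the frequencies dual to $x,y$. The \emph{widths} of $\phi$ are $\alpha=x^+-x^-$ and $\sigma=y^+-y^-$.

On a compact subset of $\cX$, the norm of the restriction to $|y|>R$, or to a strip $y\in J$, tends to $0$ uniformly as $R\to\infty$ or $|J|\to0$. The same is true in $x,\xi,\eta$. Therefore, near any compact subset of $\cA$, all the numbers just defined are bounded and the widths are bounded away from $0$. By Lemma \ref{lem:PS} it follows that the closure $\cK$ of the set
\begin{equation*}
 \{\phi\in\cA\colon\alpha=\sigma=1,\ x^+=y^+=\xi^+=\eta^+=0\}
\end{equation*}
is compact. Every element of $\cA$ can be \emph{normalized}, that is, brought into this set by an element of $\cG_0$.

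Given a minimal solution $u$, we divide its lifespan into intervals $I_k=[t_k,t_{k+1}]$, $k\in\Z$, with $\|u\|_{S(I_k)}=1$. We denote by $\alpha_k,\sigma_k,y_k,\xi_k,\eta_k$ the values of $\alpha,\sigma,y^+,\xi^+,\eta^+$ for $u(t_k)$. If $t_0=0$, each $t_k$ and each $u(t_k)$ depends continuously on $u(0)\in\cK$. By compactness, with constants independent of $u$ and $k$,
\begin{equation}\label{eq:local}
\begin{gathered}
 \alpha_{k+1}\simeq\alpha_k,\qquad\sigma_{k+1}\simeq\sigma_k,\qquad|I_k|\simeq\alpha_k\sigma_k,\\
 |\xi_{k+1}-\xi_k|\lesssim\alpha_k^{-1},\qquad|\eta_{k+1}-\eta_k|\lesssim\sigma_k^{-1},\qquad
 \bigl|y_{k+1}-y_k-\xi_k|I_k|\bigr|\lesssim\sigma_k .
\end{gathered}
\end{equation}
We shall also take \emph{limits of $u$ along a sequence} $k_n$. This means that we normalize $u(t_{k_n})$, pass to a convergent subsequence, and take the limit as a new initial datum. The result is a minimal solution. Its $k$-th time is the limit of $(t_{k_n+k}-t_{k_n})/(\alpha_{k_n}\sigma_{k_n})$. Its $k$-th widths are comparable to $\alpha_{k_n+k}/\alpha_{k_n}$ and $\sigma_{k_n+k}/\sigma_{k_n}$ for large $n$, with constants depending only on $\cK$.

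\begin{definition}\label{def:contr}
A minimal solution is \emph{contracting} if, for some $\vartheta\in(0,1)$ and all integers $j\le k$,
\begin{equation}\label{eq:contr}
 \sigma_k\lesssim\vartheta^{k-j}\sigma_j,\qquad\alpha_j\lesssim\vartheta^{k-j}\alpha_k .
\end{equation}
\end{definition}

Notice that if $u$ is contracting, so is the \emph{reflected} solution $\overline u(-t,y,x)$.

\begin{theorem}\label{the:contr}
If \eqref{eq:goal} fails, there exists a contracting solution.
\end{theorem}

\begin{proof}
Let $u$ be minimal and let $j<l$. Let $Y^\pm(t)$ be the affine functions which agree with $y^\pm(u(t))$ at $t=t_j$ and $t=t_l$. Then $d=Y^+-Y^-$ interpolates linearly between $\sigma_j$ and $\sigma_l$. Theorem \ref{the:half} applies on $[t_j,t_l]$ to the regions $D^+=\{y>Y^+\}$ and $D^-=\{y<Y^-\}$, with $\delta=2\epsilon$.

For $j\le k\le l$, the restriction of $u(t_k)$ to the strip between $Y^-$ and $Y^+$ has norm at least $\nu-4C_0\epsilon\ge\nu/2$. By compactness of $\cK$,
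\begin{equation}\label{eq:convex}
 \sigma_k\lesssim d(t_k)\le\max(\sigma_j,\sigma_l).
\end{equation}

For most $k$ we can do better. Choose $c_0>0$ such that every element of $\cK$ has norm at most $\epsilon/2$ on strips of width $c_0$. Then $\tn{\one{y>c_0}\phi}\ge\epsilon/2$ on $\cK$. For the solution with datum $\phi\in\cK$, the $S$ norms on $I_{-1}\times\{y>c_0\}$ and on $I_0\times\{y>c_0\}$ are therefore positive. They are continuous in $\phi$, so they are bounded below by some $c_1>0$.

Suppose now that $j<k<l$ and $Y^+(t_k)\le y_k+c_0\sigma_k$, and normalize $u(t_k)$. The boundary of $D^+$ is still affine, so $D^+$ contains one of the two regions above, according to the sign of the slope. Since $\|u\|_{S(D^+)}\le2C_0\epsilon$, this can happen only for a bounded number of indices $k$. The same argument applies to $D^-$. Thus there is $n_0$, independent of $j,l$, such that
\begin{equation*}
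 (1+2c_0)\sigma_k\le d(t_k)\le\max(\sigma_j,\sigma_l)
\end{equation*}
for all but $n_0$ indices $k\in(j,l)$. In particular, by moving $j$ and $l$ inwards by at most $n_0+1$ we can divide $\max(\sigma_j,\sigma_l)$ by at least $1+2c_0$. Repeating this a fixed number of times and using \eqref{eq:convex}, we find $n$ such that
\begin{equation*}
 \sigma_k\le\tfrac12\max(\sigma_{k-n},\sigma_{k+n})\qquad\text{for all }k .
\end{equation*}

Consider the sequence $(\sigma_{in})_{i\ge0}$. If it fails to decrease at one step, it at least doubles at each later step. Otherwise it is at least halved at each step. Hence for large $k$ the sequence $\sigma_k$ either grows or decays geometrically, in the sense of \eqref{eq:contr}. The same holds for $\alpha_k$. Replacing $u$ by a limit along $k_n\to+\infty$, we may assume that these alternatives hold on all of $\Z$.

Suppose that both widths decay. Then $T_+<\infty$ and $T_+-t_k\simeq\alpha_k\sigma_k$, by \eqref{eq:local}. Taking $j=0$ and $l\to\infty$ in \eqref{eq:convex} we get, for $k>0$,
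\begin{equation*}
 \sigma_k\lesssim\sigma_0\,\frac{T_+-t_k}{T_+-t_0}\simeq\sigma_k\,\frac{\alpha_k}{\alpha_0},
\end{equation*}
which is false for large $k$. Reversing time, we see that the widths cannot both grow. Thus one grows and the other decays, and it remains to exchange $x$ and $y$ if necessary.
\end{proof}

\section{Decay and analyticity estimates}\label{sec:decay}

In this section $u$ is a contracting solution. The constants may depend on $u$, but never on the time indices. By \eqref{eq:local} and \eqref{eq:contr}, $\xi_k$ converges as $k\to+\infty$ and $\eta_k$ converges as $k\to-\infty$. After a Galilean transformation both limits are $0$. Then $y_k$ converges as $k\to+\infty$, and after a translation its limit is $0$. Summing geometric series, we have
\begin{equation}\label{eq:centers}
 |\xi_k|\lesssim\alpha_k^{-1},\qquad|\eta_k|\lesssim\sigma_k^{-1},\qquad|y_k|\lesssim\sigma_k .
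\end{equation}

\begin{theorem}\label{the:exp}
There exists $\kappa>0$ such that, for all $j\in\Z$,
\begin{equation}\label{eq:exp}
 \tn{e^{\kappa|y|/\sigma_j}u(t_j)}+\tn{e^{\kappa\sigma_j|D_y|}u(t_j)}\lesssim1 .
\end{equation}
\end{theorem}

\begin{proof}
The argument is uniform in $j$, so we take $j=0$. Let $\ell$ be either of the linear forms
\begin{equation*}
 \ell=(c+t_0\xi)/\sigma_0,\qquad\ell=\alpha_0\xi .
\end{equation*}
Put $P_k=\cR(\one{I_k}F(u))$ and $G=\sum_{k\ge0}P_k$. We shall prove that $u$ is dominated by $G$ for $t\ge t_0$, and that for some large $A$
\begin{equation}\label{eq:expG}
 \|e^{|\ell|/A}G\|_{L^2(|\ell|\ge A)}\le1 .
\end{equation}
On $|\ell|<A$ the weight is bounded. Thus by \eqref{eq:norm} the first choice of $\ell$ bounds the first term of \eqref{eq:exp}, with $\kappa=1/A$. The second choice bounds $e^{\kappa\alpha_0|D_x|}u(t_0)$. Applied to the reflected solution, it bounds the second term of \eqref{eq:exp}.

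\emph{Step 1: the tail of $G$ is square integrable.} For $k\ge0$ we have
\begin{equation*}
 \frac{t_k-t_0}{\alpha_k}\lesssim\sum_{0\le i<k}\frac{\sigma_i\alpha_i}{\alpha_k}\lesssim k\vartheta^k\sigma_0 .
\end{equation*}
Using \eqref{eq:centers}, and increasing $\vartheta<1$ slightly, we obtain for both choices of $\ell$
\begin{equation}\label{eq:nested}
 |\ell|\lesssim\vartheta^k\Bigl(1+\alpha_k|\xi-\xi_k|+\frac{|c+t_k\xi-y_k|}{\sigma_k}\Bigr).
\end{equation}
The last two terms involve the coordinates of the line $(c,\xi)$ after $u(t_k)$ has been normalized. In those coordinates $P_k$ lies in a fixed compact subset of $L^2$, by Lemma \ref{lem:rays}(ii). Hence
\begin{equation}\label{eq:tight}
 \|P_k\|_{L^2}\lesssim1,\qquad\|P_k\|_{L^2(|\ell|\ge K\vartheta^k)}\le e(K),\qquad\lim_{K\to\infty}e(K)=0 .
\end{equation}
We claim that for every small $\beta>0$ there is $K$ such that
\begin{equation}\label{eq:claim}
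 \Bigl\|\sum_{k\ge j}P_k\Bigr\|_{L^2(|\ell|\ge K\vartheta^j)}\le\beta\qquad\text{for all }j\ge0 .
\end{equation}

Fix a final index $l$. By \eqref{eq:FS} and \eqref{eq:tail} there is $L=L(\beta)$ such that the free evolution $w$ of the components $|m|>L$ of $u(t_l)$ satisfies $\|w\|_S\le\beta$. The free evolution of the other components is dominated by
\begin{equation*}
 P'(c,\xi)=\Bigl(\sum_{|m|\le L}|\widehat u_m(t_l,c+t_l\xi,\xi)|^2\Bigr)^{1/2}.
\end{equation*}
This function satisfies \eqref{eq:tight} with $k=l$, if we allow the constant and the function $e$ to depend on $\beta$. Put
\begin{equation*}
 G_j=P'+\sum_{j\le k<l}P_k,\qquad b_j=\|G_j\|_{L^2(|\ell|\ge K\vartheta^j)},\qquad0\le j\le l .
\end{equation*}
By \eqref{eq:char}, $u-w$ is dominated by $G_j$ on $[t_j,t_l]$. We prove $b_j\le\beta$ by descending induction on $j$.

Let $n$ be a large integer. If $j+n\ge l$, then $b_j\le(n+1)e(K)$. Otherwise
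\begin{equation*}
 b_j\le(n+1)e(K)+\|\cR(\one{[t_{j+n},t_l]}F(u))\|_{L^2(|\ell|\ge K\vartheta^j)} .
\end{equation*}
On $[t_{j+n},t_l]$ we write $u=\sum_{i\ge n}h_i$ as follows. For $i>n$, $h_i$ is the part of $u-w$ carried by the lines with $K\vartheta^{j+i}\le|\ell|<K\vartheta^{j+i-1}$. The term $h_n$ is the sum of $w$ and the part of $u-w$ with $|\ell|\ge K\vartheta^{j+n}$. By the induction hypothesis, $\|h_n\|_S\lesssim\beta$. By the induction hypothesis and \eqref{eq:tight}, each other $h_i$ is dominated by a function of $L^2$ norm at most $C_\beta i$.

We expand $F(u)$ into trilinear terms. To the term containing only $h_n$ we apply Lemma \ref{lem:rays}(ii). To the others we apply Lemma \ref{lem:rays}(iii), with $\delta=\vartheta^{i-1}$, where $i$ is the largest index present. This gives
\begin{equation*}
 b_j\le(n+1)e(K)+C\beta^3+C_\beta\sum_{i>n}i^5\vartheta^{i/3}.
\end{equation*}
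For small $\beta$ we can choose first $n$ and then $K$, independently of $j$ and $l$, so that each term is at most $\beta/3$. This closes the induction, and \eqref{eq:claim} follows as $l\to\infty$. In particular
\begin{equation}\label{eq:Gbounds}
 \|G\|_{L^2(|\ell|\ge K)}\le\beta,\qquad\|G\|_{L^2(|\ell|\ge K\vartheta^j)}\lesssim1+j .
\end{equation}

\emph{Step 2: a convolution inequality.} By \eqref{eq:nested}, each $\widehat u_m(t_l,c+t_l\xi,\xi)$ tends to $0$ in $L^2(|\ell|\ge\delta)$ as $l\to\infty$, for every $\delta>0$. Letting $t'=t_l\to T_+$ in \eqref{eq:char}, we see that $u$ is dominated by $G$ for $t\ge t_0$.

For nonnegative functions $H_1,H_2,H_3$ define, with $y=c+t\xi$,
\begin{equation*}
 Q(H_1,H_2,H_3)(c,\xi)=\frac1{2\pi}\iiint H_1^t(y,\xi_1)H_2^t(y,\xi_2)H_3^t(y,\xi-\xi_1+\xi_2)\,d\xi_1\,d\xi_2\,dt .
\end{equation*}
If $H_i\in L^2$, this equals $\cR(f_1\overline{f_2}f_3)$ where $\widehat f_i=H_i^t$, so Lemma \ref{lem:rays} applies to $Q$. Writing $\widehat{F(u)}$ as a convolution in $\xi$, we obtain
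\begin{equation}\label{eq:conv}
 G\le Q(G,G,G).
\end{equation}
To justify this, first keep only the components $|m|\le L$ of $u$. They are dominated by $G$, and also by an $L^2$ function on each $I_k$. Then let $L\to\infty$, using convergence in $S(I_k)$.

\emph{Step 3: exponential weights.} We use a truncated weight, as in \cite{EHL}. For $\Lambda\ge0$ let
\begin{equation*}
 W=\exp(\min(|\ell|,\Lambda)/A),\qquad X(\Lambda)=\|WG\|_{L^2(|\ell|\ge A)},\qquad\sqrt A\ge K .
\end{equation*}
The four lines occurring in $Q$ pass through the same point $(t,y)$, so the values of $\ell$ on them satisfy $\ell=\ell_1-\ell_2+\ell_3$. Hence \eqref{eq:conv} implies $WG\le Q(WG,WG,WG)$.

We split each factor $WG$ into the part $|\ell|\ge A$, the part $\sqrt A\le|\ell|<A$, and the parts $\sqrt A\,\vartheta^{i+1}\le|\ell|<\sqrt A\,\vartheta^i$ for $i\ge0$. By \eqref{eq:Gbounds} their norms are $X$, $O(\beta)$ and $O(1+i)$ respectively. When parts of the last type occur, we apply Lemma \ref{lem:rays}(iii) to the one with the largest $i$, with $\delta=\vartheta^i/\sqrt A$. We obtain
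\begin{equation*}
 X\le C(X+\beta)^3+CA^{-1/6}(1+X)^2 .
\end{equation*}
If $\beta$ is small and $A$ is large, $X\le2\beta$ implies $X\le\beta$. Since $X$ is continuous and $X(0)\le\beta$, we have $X(\Lambda)\le\beta$ for all $\Lambda$. This proves \eqref{eq:expG}.
\end{proof}

We next show that the tail of $u$ solves a closed problem with small data. The idea is related to the exterior analysis of nonradiative waves in \cite{DKM}. If $T_+<\infty$, we extend $u$ by $0$ for $t\ge T_+$.

Let $D=\{t\ge t_j,\ y>Y_*\}$ with $Y_*>0$, and assume that $h=\one{y>Y_*}u(t_j)$ satisfies $\tn h\le\epsilon_0/2$. By \eqref{eq:exp}, $\tn{\one{y>Y_*}u(t_l)}\to0$ as $l\to\infty$. Applying Theorem \ref{the:half} on $[t_j,t_l]$ we get
\begin{equation}\label{eq:ext}
 \|u\|_{S(D)}\le C_0\tn h .
\end{equation}
In the limit the second term of \eqref{eq:split} disappears. Thus $v=u|_D$ satisfies on $D$
\begin{equation}\label{eq:volterra}
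 \widehat v(t,y,\xi)=
 \begin{cases}
 \displaystyle\widehat h(y-(t-t_j)\xi,\xi)-i\int_{t_j}^t\widehat{F(v)}(\tau,y-(t-\tau)\xi,\xi)\,d\tau&\text{if }\xi<0,\\[3mm]
 \displaystyle i\int_t^\infty\widehat{F(v)}(\tau,y-(t-\tau)\xi,\xi)\,d\tau&\text{if }\xi>0 .
 \end{cases}
\end{equation}
This is true also for $t\ge T_+$. Indeed, the second line is then $0$, while the first is the limit of $\widehat u(t_l,y-(t-t_l)\xi,\xi)$, which is $0$ as well. Equation \eqref{eq:volterra} is invariant under the shifts $v\mapsto v(t,x,y+z)$ with $z\ge0$, and under the dilations
\begin{equation}\label{eq:dil}
 v_a(t,x,y)=e^{a/2}v\bigl(t_j+e^a(t-t_j),\,x,\,Y_*+e^a(y-Y_*)\bigr),\qquad a\in\R,
\end{equation}
provided $h$ is transformed accordingly.

We now add to \eqref{eq:volterra} its complex conjugate, and regard $\overline v$ and $\overline h$ as independent of $v$ and $h$. We obtain a polynomial equation for a pair $\mathbf v$, with a pair $\mathbf h$ as datum. The norm of a pair is the larger of the two norms. By \eqref{eq:FS} and Lemma \ref{lem:rays}, the equation is a contraction on a small ball of $S(D)$ when $\tn{\mathbf h}<\epsilon_1$, with $\epsilon_1$ independent of $D$. The Picard iterates converge uniformly. Hence the solution $\Psi(\mathbf h)\in S(D)$, and its value in $\cX$ at any fixed time, are holomorphic functions of $\mathbf h$. Decreasing $\epsilon_1$, we may assume that both have norm at most $1$ and that, by \eqref{eq:ext} and uniqueness,
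\begin{equation*}
 \Psi(h,\overline h)=\mathbf u|_D,\qquad\mathbf u=(u,\overline u).
\end{equation*}

In the distant past $u$ is analytic in a wide strip, and the map $\Psi$ transmits this analyticity to the tail at all later times. The union of the resulting half strips contains a sector. The precise statement is the following.

\begin{theorem}\label{the:sector}
There exist $R_1,C_1$ such that, for all $k\in\Z$ and all integers $n\ge0$,
\begin{equation}\label{eq:sector}
 \tn{\one{y>R_1\sigma_k}\,y^n\partial_y^n\mathbf u(t_k)}\le\frac{\epsilon_1}8\,C_1^nn! .
\end{equation}
\end{theorem}

\begin{proof}
Let $j\le k$, take $Y_*=R\sigma_j$, and put $\mathbf h_z=\one{y>R\sigma_j}\mathbf u(t_j,x,y+z)$. By Theorem \ref{the:exp}, if $\kappa_1<\min(1,\kappa/2)$, this is holomorphic in the half strip
\begin{equation*}
 \Re z>0,\qquad|\Im z|<\kappa_1\sigma_j,
\end{equation*}
and $\tn{\mathbf h_z}\lesssim e^{-\kappa R}+\kappa_1/\kappa$ there. We fix $R$ and $\kappa_1$ so that $\tn{\mathbf h_z}<\epsilon_1$. Then $Z(z)=\Psi(\mathbf h_z)(t_k)$ is holomorphic in the half strip, with norm at most $1$. For real $z>0$, shift invariance and \eqref{eq:exp} give
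\begin{equation*}
 Z(z)=\one{y>R\sigma_j}\mathbf u(t_k,x,y+z),\qquad\tn{Z(z)}\lesssim e^{-\kappa R\sigma_j/\sigma_k}.
\end{equation*}
We apply the two constants theorem in the upper and lower halves of the half strip. It gives $\tn{Z(z)}\lesssim e^{-c_2\sigma_j/\sigma_k}$ on the disc $|z-\sigma_j|\le\kappa_1\sigma_j/2$, for some $c_2>0$. By Cauchy's inequalities,
\begin{equation}\label{eq:cauchy}
 \tn{\one{y>(R+1)\sigma_j}\partial_y^n\mathbf u(t_k)}\lesssim n!\,\Bigl(\frac2{\kappa_1\sigma_j}\Bigr)^ne^{-c_2\sigma_j/\sigma_k}.
\end{equation}

Since $\sigma_{j-1}\simeq\sigma_j$ and $\sigma_j\to\infty$ as $j\to-\infty$, for a suitable $C$ the intervals $(R+1)\sigma_j<y\le C\sigma_j$ with $j\le k$ cover the half line $y>(R+1)\sigma_k$. On each of them we use \eqref{eq:cauchy} and $y^n\le(C\sigma_j)^n$. For $R_1\ge R+1$, the left hand side of \eqref{eq:sector} is therefore bounded by a constant times
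\begin{equation*}
 n!\,(2C/\kappa_1)^n\sum_{j\le k,\ C\sigma_j>R_1\sigma_k}e^{-c_2\sigma_j/\sigma_k}.
\end{equation*}
By \eqref{eq:contr}, the sum tends to $0$ as $R_1\to\infty$, uniformly in $k$.
\end{proof}

\section{Scattering for the Alber equation}\label{sec:scatt}

We keep the notations of Section \ref{sec:decay}, and measure the tail of the contracting solution $u$ by
\begin{equation*}
 \mathcal E(T,Y)=\|u\|_{S(t>T,\ y>Y)} .
\end{equation*}
This quantity is nonincreasing in both variables. By \eqref{eq:exp} and \eqref{eq:ext}, for large $R$ and all $k$,
\begin{equation}\label{eq:upper}
 \mathcal E(t_k,R\sigma_k)\lesssim e^{-\kappa R}.
\end{equation}
Each $u(t_k)$ is nonzero and analytic in $y$, so it does not vanish on any half plane $y>Y$. By continuity in time,
\begin{equation}\label{eq:positive}
 \mathcal E(T,Y)>0\qquad\text{for all }T<T_+\text{ and }Y\in\R .
\end{equation}

We now use complex dilations, in the spirit of \cite{BC}. Fix $j$, take $Y_*=R_1\sigma_j$, and let $\mathbf h_a$ be the datum $\one{y>Y_*}\mathbf u(t_j)$ dilated as in \eqref{eq:dil}. By Theorem \ref{the:sector} and Taylor's formula, for small real $a$ we have
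\begin{equation*}
 \mathbf h_a=e^{a/2}\sum_{n\ge0}\frac{(e^a-1)^n}{n!}\,\one{y>Y_*}(y-Y_*)^n\partial_y^n\mathbf u(t_j).
\end{equation*}
The series converges in $\cX$, with norm less than $\epsilon_1$, on a complex disc $|a|<\theta$ whose radius depends only on $C_1$. Real dilations form a group of isometries of $\cX$. Hence $\mathbf h_a$ extends holomorphically to the whole strip $|\Im a|<\theta$, with the same bound.

For $\tau>0$ and $Y\ge Y_*$, the function
\begin{equation*}
 a\mapsto\log\|\Psi(\mathbf h_a)\|_{S(t>t_j+\tau,\ y>Y)}
\end{equation*}
is thus subharmonic (or identically $-\infty$) and nonpositive in the strip. For real $a$, $\Psi(\mathbf h_a)$ is the dilate of $\mathbf u$. So the function equals $\log\mathcal E(t_j+\tau,Y)$ at $a=0$, and it is at most $\log\mathcal E(t_j+2\tau,Y)$ on the half line $a\ge\log2$. Let $\omega\in(0,1)$ be the harmonic measure at $0$ of this half line in the slit strip; it depends only on $\theta$. The two constants theorem gives
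\begin{equation}\label{eq:harnack}
 \mathcal E(t_j+\tau,Y)\le\mathcal E(t_j+2\tau,Y)^\omega\qquad\text{for all }j\in\Z,\ \tau>0,\ Y\ge R_1\sigma_j .
\end{equation}
The essential point is that $\omega$ does not depend on $\tau$.

If $T_+$ were finite, we could choose $\tau$ with $t_j+\tau<T_+\le t_j+2\tau$. The right hand side of \eqref{eq:harnack} would vanish, contradicting \eqref{eq:positive}. Thus $T_+=\infty$, and by reflection $T_-=-\infty$. This applies to every contracting solution. We deduce that for every $A>0$ there is $n'$ such that
\begin{equation}\label{eq:past}
 t_k-t_{k-n'}\ge A|I_k|\qquad\text{for all }k .
\end{equation}
Indeed, otherwise there are indices $k_n$ with $t_{k_n}-t_{k_n-n}<A|I_{k_n}|$. A limit of $u$ along $k_n$ is then a contracting solution with $T_->-\infty$.

Now put
\begin{equation*}
 \Phi(R)=\inf_{k\in\Z}\bigl(-\log\mathcal E(t_k,R\sigma_k)\bigr).
\end{equation*}
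By \eqref{eq:upper} and \eqref{eq:positive}, for large $R$,
\begin{equation}\label{eq:Phi}
 \kappa R-C\le\Phi(R)<\infty .
\end{equation}
Let $K=2/\omega$, and choose $n$ such that $K\sigma_{k+n}\le\sigma_k$ for all $k$. By \eqref{eq:local} and \eqref{eq:past} there is $n'$ such that $t_k-t_{k-n'}\ge t_{k+n}-t_k$ for all $k$. We apply \eqref{eq:harnack} with $j=k-n'$, $\tau=t_k-t_j$ and $Y=R\sigma_k$. By \eqref{eq:local} this is allowed for all $R$ above a threshold independent of $k$. We obtain
\begin{equation*}
 \mathcal E(t_k,R\sigma_k)\le\mathcal E(t_{k+n},R\sigma_k)^\omega\le\mathcal E(t_{k+n},KR\sigma_{k+n})^\omega\le e^{-\omega\Phi(KR)} .
\end{equation*}
Hence $\Phi(KR)\le\frac K2\Phi(R)$ for all large $R$. Iterating, $\Phi(K^iR)/K^i\to0$ as $i\to\infty$, which contradicts \eqref{eq:Phi}.

Therefore no contracting solution exists, and by Theorem \ref{the:contr} estimate \eqref{eq:goal} holds for every $B$. In terms of the original equation, this gives our main result.

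\begin{theorem}\label{the:main}
Let $1\le p<3/2$ and let $q,r$ be as in \eqref{eq:exps}. For every selfadjoint $\gamma_0\in\Sch^p(L^2(\R^2))$, the Alber equation \eqref{eq:alber} has a unique global solution $\gamma\in C(\R;\Sch^p)$, which depends continuously on $\gamma_0$. There is a nondecreasing function $C$, depending only on $p$ and $r$, such that
\begin{equation}\label{eq:main}
 \|\rho_\gamma\|_{L^{q/2}(\R;L^{r/2}(\R^2))}\le C(\|\gamma_0\|_{\Sch^p}).
\end{equation}
Moreover there exist $\gamma_\pm\in\Sch^p$ such that
\begin{equation}\label{eq:scatt}
 \lim_{t\to\pm\infty}\|\gamma(t)-e^{it\square}\gamma_\pm e^{-it\square}\|_{\Sch^p}=0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $\|\gamma_0\|_{\Sch^p}\le B$. List the positive eigenvalues as $\lambda_1\ge\lambda_2\ge\cdots$ and the negative ones as $\lambda_{-1}\le\lambda_{-2}\le\cdots$, with orthonormal eigenfunctions $f_m$. Put $\phi_m=|\lambda_m|^{1/2}f_m$, and $\phi_m=0$ for the unused indices. Since $|\lambda_m|\le B|m|^{-1/p}$, we have $\phi\in\cB$. By \eqref{eq:goal}, the solution $u$ of \eqref{eq:sys} is global, and $\|u\|_S$ is bounded in terms of $B$. Then
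\begin{equation*}
 \gamma(t)=\sum_m\sgn(m)\,|u_m(t)\rangle\langle u_m(t)|
\end{equation*}
solves \eqref{eq:alber}, and \eqref{eq:main} follows from $|\rho_\gamma|\le|u|^2$. Each $e^{-it\square}u_m(t)$ is continuous in $L^2$ and converges as $t\to\pm\infty$. The terms with $|m|>L$ have total $\Sch^p$ norm $(\sum_{|m|>L}|\lambda_m|^p)^{1/p}$ at all times. This proves continuity in $t$ and \eqref{eq:scatt}.

Conversely, let $V$ be the potential of any solution in the sense of Definition \ref{def:sol}. By \eqref{eq:FS} and a contraction argument for the linear equation, $U_V(t)\phi$ belongs to $S_{loc}$. It solves \eqref{eq:sys}, so it coincides with $u$. This proves uniqueness.

The same argument applies when $\phi$ is replaced by the sequence obtained by applying the square roots of the positive and negative parts of $\gamma_0$ to a fixed orthonormal basis. This sequence depends continuously on $\gamma_0\in\Sch^p$ in operator norm, and it is locally bounded in $\Sch^{2p}$. Since $s>2p$, it depends continuously on $\gamma_0$ in $\cX$. Thus on compact time intervals $V$ depends continuously on $\gamma_0$, and so do $U_V(t)$, in operator norm, and $\gamma(t)$, in $\Sch^p$.
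\end{proof}

\begin{remark}\label{rem:trace}
If $\gamma_0$ has finite trace norm, then $\phi\in L^2(\R^2;E)$ and $u$ is dominated by the $L^2$ function $|\widehat\phi|+\cR F(u)$. By Lemma \ref{lem:rays}, all the admissible norms of $u$ are then bounded in terms of $\|\gamma_0\|_{\Sch^1}$. In particular every $L^2$ solution of \eqref{eq:hnls} is global, belongs to $L^4(\R^3)$, and scatters.
\end{remark}

\end{document}
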